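\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\begin{document}

\title{Tur\'an numbers of long even cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $ex(n,C_{2k})$ be the largest size of an $n$-vertex graph with no cycle of length exactly $2k$. Allen, \L uczak, Polcyn, and Zhang (2023) asked whether this function becomes tractable when $k$ grows with $n$. Their question started the study of Ramsey numbers of long even cycles versus stars and books. We answer it down to $k=C\log n/\log\log n$, which is optimal up to the constant $C$. For large $k$, the Erd\H{o}s--Gallai bound $(k-\frac12)(n-1)$ holds for $C_{2k}$-free graphs whenever $n<2(k-1)(k+2)$, and fails at $n=2(k-1)(k+2)$. For $2k^3\le n\le k^{ck}$, the excess over this bound is asymptotic to $k\,(ex(t,\{C_3,\dots,C_k\})-t)$, where $t=\lfloor n/2k\rfloor$. Thus the leading term is determined, and finding the next term is equivalent to the girth problem.
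\end{abstract}

\section{Introduction}

The Tur\'an number $ex(n,\mathcal F)$ of a graph or family $\mathcal F$ is the greatest number of edges in an $\mathcal F$-free graph of order $n$. We write $C_m$ for the cycle with $m$ edges. When all long cycles are forbidden, the basic result is the following.

\begin{theorem}[Erd\H{o}s and Gallai \cite{EG}]\label{eg}
An $n$-vertex graph with no cycle longer than $\ell\ge2$ has at most $\ell(n-1)/2$ edges.
\end{theorem}

For $\ell=2k-1$ the bound is $(k-\frac12)(n-1)$. It is attained by connected graphs all of whose blocks are $K_{2k-1}$.

Forbidding the single length $2k$ is much harder. Bondy and Simonovits \cite{BS} proved that $ex(n,C_{2k})\le100kn^{1+1/k}$, and Verstra\"ete \cite{V} lowered the coefficient to $8(k-1)$. Pikhurko gave another bound valid for all parameters.

\begin{theorem}[Pikhurko \cite{P}]\label{pik}
For $k\ge2$ and $n\ge1$, $ex(n,C_{2k})\le(k-1)n^{1+1/k}+16(k-1)n$.
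\end{theorem}

Bukh and Jiang \cite{BJ} and He \cite{He} improved the coefficient further when $n$ is very large in terms of $k$. None of these bounds gives an asymptotic value for large $k$.

Allen, \L uczak, Polcyn, and Zhang \cite{ALPZ} asked whether the problem gets easier if $k$ grows with $n$. They treated a minimum degree version, the Ramsey number $R(C_{2k},K_{1,n})$, for $n=O(k^{10/9})$. They also remarked that their technique shows that forbidding $C_{2k}$ costs as many edges as forbidding all cycles of length at least $2k$, provided $n$ is not much larger than $k$. Their Ramsey theorem was extended to books, in a similar polynomial range, by Hu, Lin, \L uczak, Ning, and Peng \cite{HLLNP} and by Lin and Song \cite{LS}.

In this paper we take up the original question. We first locate the exact point at which the Erd\H{o}s--Gallai bound stops forcing a cycle of length $2k$.

\begin{theorem}\label{main1}
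Let $k$ be sufficiently large. If $n<2(k-1)(k+2)$, then
\[
ex(n,C_{2k})\le(k-\tfrac12)(n-1),
\]
with equality when $2k-2$ divides $n-1$. The inequality is false for $n=2(k-1)(k+2)$.
\end{theorem}

The \emph{cycle rank} of a graph with $v$ vertices, $e$ edges and $\kappa$ components is $e-v+\kappa$. Put
\[
\mu_g(t)=ex(t,\{C_3,\dots,C_g\})-t+1.
\]
This is the largest cycle rank of a graph with at most $t$ vertices and girth greater than $g$. Our main result describes what happens for larger $n$.

\begin{theorem}\label{main2}
There is a constant $c>0$ such that, for all sufficiently large $k$ and $2k^3\le n\le k^{ck}$,
\[
ex(n,C_{2k})=(k-\tfrac12)n+\Big(1+O\Big(\frac1{\log k}\Big)\Big)\,k\,\mu_k\big(\lfloor n/2k\rfloor\big).
\]
\end{theorem}

{\em Remark.} The second term is $o(kn)$ by Lemma \ref{mu} below, so $ex(n,C_{2k})\sim kn$ in this range. The range is optimal up to the value of $c$. Indeed, when $n\ge k^{Ck}$ for a large constant $C$, the graphs of Lazebnik, Ustimenko, and Woldar \cite{LUW} make the right side exceed the bound in Theorem \ref{pik}. Note that the relevant girth is $k$, not $2k$.

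\medskip
One consequence is an estimate with no upper restriction on $n$. It interpolates between the Erd\H{o}s--Gallai and Bondy--Simonovits theorems.

\begin{corollary}\label{cor1}
There are constants $c_1,c_2>0$ such that, for all sufficiently large $k$ and all $n\ge2k^3$,
\[
(k-1)n+\tfrac12n^{1+c_1/k}\le ex(n,C_{2k})\le(k-1)n+\tfrac12n^{1+c_2/k}.
\]
\end{corollary}

A bound on the number of edges also applies to several colors at once. The book $B_n^{(q)}$ is the join of $K_q$ with $n$ independent vertices. Let $R_r(C_m;B_n^{(q)})$ be the least $N$ such that every $(r+1)$-edge-coloring of $K_N$ has a $C_m$ in one of the first $r$ colors or a $B_n^{(q)}$ in the last.

\begin{corollary}\label{cor2}
There is a constant $C$ such that, for fixed $q,r\ge1$, $n\to\infty$, and even $m$ with $C\log n/\log\log n\le m\le n^{1/4}$, we have $R_r(C_m;B_n^{(q)})=n+(qr+o(1))m$.
\end{corollary}

Two earlier ideas are used in the proof. Keevash, Long, and Skokan \cite{KLS} met the threshold $\log n/\log\log n$ for cycle-complete Ramsey numbers. From them we take the device of finding ``hubs'' by dependent random choice and stringing them along a cycle. Counting the overlaps of dense pieces through an incidence graph comes from \cite{ALPZ,HLLNP,LS}. There the incidence graph is a forest; here its cycle rank produces the second term.

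\medskip\noindent
{\bf Notation.} We write $e(X)$ for the number of edges inside a vertex set $X$. A single vertex counts as a path and as a star. ``Disjoint'' means vertex-disjoint, and logarithms are natural. Throughout,
\[
\beta=10^{-7},\qquad J=10^8,
\]
the constant $c>0$ is sufficiently small in terms of $\beta$ and $J$, and $k$ is sufficiently large. A graph is \emph{admissible} if it is $C_{2k}$-free and has at most $k^{ck}$ vertices. By Theorem \ref{pik}, an admissible graph satisfies $e(X)\le k^{1.01}|X|$ for every $X$.

\medskip\noindent
Section \ref{lb} contains the constructions, and Section \ref{tools} lists the tools. Section \ref{prop} develops the structure of admissible graphs. The upper bounds and the corollaries are proved in Section \ref{ub}.

\section{Constructions of the lower bounds}\label{lb}

We begin with standard estimates for the girth problem. Erd\H{o}s and Sachs \cite{ES} showed that for $d,g\ge3$ there is a $d$-regular graph of girth greater than $g$ on at most $d^{2g}$ vertices.

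\begin{lemma}\label{mu}
(i) For $g\ge3$ and $t\ge1$, $\mu_g(t)\le t^{1+1/\lfloor g/2\rfloor}-t$.

(ii) There is a constant $a>0$ such that $\mu_k(t)\ge t^{1+a/k}-t\ge at(\log t)/k$ for all $t\ge k^2$.
\end{lemma}

\begin{proof}
(i) Let $R=\lfloor g/2\rfloor$, and let $B_i$ be the ball of radius $i$ about a vertex. Some $i<R$ has $|B_{i+1}|\le t^{1/R}|B_i|$. The edges meeting $B_i$ form a tree on $B_{i+1}$. Deleting $B_i$ and repeating, we count at most $t^{1+1/R}-1$ edges.

(ii) If $t\ge3^{4k}$, let $d=\lfloor t^{1/(2k)}\rfloor\ge9$. Disjoint copies of a $d$-regular Erd\H{o}s--Sachs graph give $\mu_k(t)\ge(d-2)t/4$, which suffices. Otherwise let $g=\lfloor(\log t)/10\rfloor\le k$, and take a cubic graph of girth greater than $g$ on $v\le t^{1/4}$ vertices. Replace each edge by a path of length $\lceil k/g\rceil$. The result has girth greater than $k$, cycle rank at least $v/2$, and at most $3vk/g\le t$ vertices. Disjoint copies give $\mu_k(t)\ge tg/(12k)$. This suffices because $(\log t)/k$ is bounded.
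\end{proof}

\begin{lemma}\label{reg}
Let $k^2\le t\le k^{ck}$. There is a graph of girth greater than $k$ with at most $(1-k^{-0.1})t$ vertices, all degrees in $[2,\sqrt k]$, and cycle rank at least $(1-O(k^{-0.1}))\mu_k(t)$.
\end{lemma}

\begin{proof}
Put $\mu=\mu_k(t)$, so that $k\le\mu\le k^{0.01}t$. Take a connected extremal graph and repeatedly remove leaves. Then $\sum_x(d(x)-2)<2\mu$. Replace each vertex of degree above $\sqrt k$ by a path, distributing its edges so that all degrees lie in $[2,\sqrt k]$. This needs only $O(\mu/\sqrt k)\le k^{-0.4}t$ new vertices. It preserves the cycle rank and does not lower the girth.

Assign each maximal path of vertices of degree two to an adjacent vertex of larger degree. For $d(x)\ge3$, let $P_x$ consist of $x$ and the paths assigned to it. Deleting $P_x$ lowers the cycle rank by at most $d(x)$, and these degrees sum to at most $6\mu$. Delete the sets $P_x$ in increasing order of $d(x)/|P_x|$ until a proportion $2k^{-0.1}$ of the vertices is gone. The rank drops by at most $12k^{-0.1}\mu+\sqrt k$. Finally, repeatedly remove vertices of degree at most one.
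\end{proof}

Let $\Gamma$ be a connected graph with $t'$ vertices, cycle rank $\rho$, and maximum degree at most $\sqrt k$. Take a copy of $K_{2k-1}$ for each vertex of $\Gamma$. For each edge of $\Gamma$, identify one previously unused vertex from each of the two corresponding cliques, and call the resulting vertex a \emph{joint}. This gives a graph $\widehat\Gamma$ of order $n'=(2k-1)t'-e(\Gamma)$ with
\begin{equation}\label{count}
e(\widehat\Gamma)=t'\binom{2k-1}2=(k-\tfrac12)(n'-1+\rho).
\end{equation}
A cycle of $\widehat\Gamma$ either lies in one clique, and is then shorter than $2k$, or follows a closed trail of $\Gamma$.

\medskip
(i) For Theorem \ref{main1}, take $\Gamma=C_{k+2}$, so $n'=2(k-1)(k+2)$. In $k-1$ of the cliques delete the edge between the two joints. Every cycle not confined to a clique now has length at least $(k+2)+(k-1)>2k$. By (\ref{count}) there remain $(k-\frac12)(n'-1)+\frac12$ edges. The equality case of the theorem is given by copies of $K_{2k-1}$ sharing one vertex.

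\medskip
(ii) For Theorem \ref{main2}, let $t=\lfloor n/2k\rfloor$ and $\mu=\mu_k(t)$. Apply the construction to each component of the graph in Lemma \ref{reg}, and delete all edges between joints. This removes $\sum_x\binom{d(x)}2\le t+6\sqrt k\mu$ edges. Every cycle not confined to a clique now has length at least $2(k+1)$. Glue these graphs and as many further copies of $K_{2k-1}$ as possible at one vertex, and add fewer than $2k$ isolated vertices to reach order $n$. Then
\[
ex(n,C_{2k})\ge(k-\tfrac12)n+(1-O(k^{-0.1}))k\mu-O(t+k^2).
\]
Since $k^2\le t=O(k\mu/\log k)$ by Lemma \ref{mu}(ii), this is the required lower bound.

\section{Useful lemmas}\label{tools}

We quote three known results.

\begin{lemma}[Pikhurko {\cite[Claim 3.1]{P}}]\label{theta}
In a $C_{2k}$-free graph, let $V_i$ be the set of vertices at distance $i$ from a fixed vertex. For $i\le k-1$, the bipartite graph between $V_i$ and $V_{i+1}$ has no cycle of length at least $2k$ with a chord.
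\end{lemma}

\begin{lemma}[Verstra\"ete \cite{V}]\label{ver}
Let $\ell\ge3$. A connected bipartite graph of average degree at least $4\ell$ has cycles of $\ell$ consecutive even lengths, the smallest of which is at most twice its radius.
\end{lemma}

\begin{lemma}[Williamson \cite{W}]\label{will}
In a graph of order $r$ and minimum degree at least $r/2+1$, any two vertices are the ends of a Hamiltonian path.
\end{lemma}

Two elementary observations will also be needed.

\begin{lemma}\label{ball}
Let $R\ge1$ be an integer. A graph of order $n$ and average degree $d$ has a connected bipartite subgraph of radius at most $R$ and average degree at least $d/(4n^{1/R})$.
\end{lemma}

\begin{proof}
Pass to a bipartite subgraph of minimum degree at least $d/4$, and let $B_i$ be its ball of radius $i$ about a vertex. Some $i<R$ has $|B_{i+1}|\le n^{1/R}|B_i|$. Take $B_{i+1}$.
\end{proof}

\begin{lemma}\label{proj}
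Suppose that one class of a bipartite multigraph has $t\ge1$ vertices, and that every cycle contains more than $g\ge3$ of them. Then the cycle rank is at most $\mu_g(t)$.
\end{lemma}

\begin{proof}
Contract each non-isolated vertex of the other class into one of its neighbors, and discard the isolated ones. The cycle rank is unchanged, and the resulting graph has girth greater than $g$.
\end{proof}

\section{Properties for the $C_{2k}$-free graphs}\label{prop}

In this section $G$ is an admissible graph, and
\[
h=k^{0.99},\qquad b=k^{0.9},\qquad s=k^{0.8}.
\]

\subsection{Hubs and clusters}

\begin{definition}
A hub is a bipartite subgraph $Q$ with at most $2k$ vertices and minimum degree at least $h$, with a distinguished class $A(Q)$ in which any two vertices have at least $h$ common neighbors in $Q$.
\end{definition}

A greedy choice gives the following property.

\medskip\noindent
$(*)$ If $x,y\in A(Q)$ are distinct and $|Z\cap V(Q)|\le h/2$, then $Q$ has an $(x,y)$-path of every even length in $[2,h/4]$ with no inner vertex in $Z$.

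\begin{lemma}\label{hub}
Every admissible graph of average degree at least $k^{1-\beta}$ contains a hub.
\end{lemma}

\begin{proof}
Apply Lemma \ref{ball} with $R=k$ and take the densest pair of consecutive distance classes from the center. By Lemma \ref{theta}, we obtain a bipartite subgraph of minimum degree at least $d=k^{1-2\beta}$ in which no cycle of length at least $2k$ has a chord.

Let $v_1v_2\ldots$ be a longest path in this subgraph, and put $S=\{v_i:i<2k\}$. All neighbors of $v_1$ lie in $S$. For each such neighbor $v_j$, the path $v_{j-1}\ldots v_1v_jv_{j+1}\ldots$ is also longest, so all neighbors of $v_{j-1}$ lie in $S$. Hence $S$ contains disjoint sets $A_0,B_0$ such that $|A_0|\ge d$ and each vertex of $A_0$ has at least $d$ neighbors in $B_0$.

We use dependent random choice. Pad $B_0$ to size $2k$ with isolated vertices and sample $2000$ of its vertices independently. Their common neighborhood in $A_0$ has expected size at least $d(d/2k)^{2000}\ge2k^{0.999}$. The expected number of pairs in it with fewer than $k^{0.999}$ common neighbors is at most $2k^2(k^{-0.001}/2)^{2000}<1$. So there is $A_1\subseteq A_0$ of size at least $k^{0.999}$ in which all pairs have at least $k^{0.999}$ common neighbors.

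Now repeatedly delete any vertex of $B_0$ with fewer than $h$ surviving neighbors in $A_1$, and any vertex of $A_1$ that has lost $k^{0.999}/4$ neighbors. At most $8kh/k^{0.999}<|A_1|/2$ vertices of $A_1$ are deleted. What remains is a hub.
\end{proof}

An edge $uv$ is \emph{anchored} at a hub $Q$ if $u\in V(Q)$ and $v$ has at least $2b$ neighbors in $V(Q)$. Choose hubs one after another, each consisting of edges not anchored at an earlier one, for as long as possible. From now on ``hub'' means a chosen hub. Let $G_0$ be the graph of edges that remain unanchored. By Lemma \ref{hub},
\begin{equation}\label{sparse}
\text{every subgraph of $G_0$ has average degree less than $k^{1-\beta}$.}
\end{equation}
If $Q'$ is chosen after $Q$, each vertex of $Q'$ has fewer than $2b$ $Q'$-neighbors in $V(Q)$. Counting these edges gives
\begin{equation}\label{inter}
|V(Q)\cap V(Q')|\le4kb/h=4k^{0.91}.
\end{equation}

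Put $L_0(Q)=A(Q)$, and let $L_j(Q)$ be the set of vertices with at least $b$ neighbors in $L_{j-1}(Q)$. These \emph{levels} may overlap. The vertices of $Q$, and the ends of all edges anchored at $Q$, lie in levels $0,1,2$. Put $L(Q)=\bigcup_{j\le J}L_j(Q)$.

Let $u\in L_i(Q)$ and $v\in L_j(Q)$ be distinct, with $i,j\le J+1$. Descend from both through the levels to $A(Q)$, and join the two vertices reached through a common neighbor in $Q$. This gives a $(u,v)$-path of length $i+j+2$, which we call a \emph{pass}. Its inner vertices lie in $L(Q)$ and can be chosen to avoid any $b/2$ given vertices. By $(*)$ a pass can be \emph{stretched} by any even amount up to $h/5$, provided at most $h/2$ vertices of $Q$ have to be avoided.

Two hubs $Q,Q'$ are \emph{linked} if there are at least $k^{0.4}$ disjoint paths of length at most two from $L(Q)$ to $L(Q')$. For each component of the graph of links, the union $U$ of the sets $L(Q)$ over its hubs is a \emph{cluster}. Let $U^+$ be obtained from $U$ by adding the sets $L_{J+1}(Q)$ for these hubs.

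\begin{lemma}\label{cluster}
Every cluster $U$ has fewer than $k^{0.02}$ hubs. They can be given labels $\psi(Q)\in\mathbb Z_2$ with the following property. Let $u\in L_i(Q)$ and $v\in L_j(Q')$ be distinct, where $Q,Q'$ are hubs of $U$ and $i,j\le J+1$. If $|Z|\le k^{0.3}$ and
\[
k^{0.03}\le\ell\le k^{0.9},\qquad \ell\equiv i+j+\psi(Q)+\psi(Q')\pmod2,
\]
then $G$ has a $(u,v)$-path of length $\ell$ with no inner vertex in $Z$.
\end{lemma}

\begin{proof}
Give a path of length $r$ from $L_i(Q)$ to $L_j(Q')$ the \emph{sign} $i+r+j\bmod2$, fixing one level for each end. For each link keep at least half of its paths, all of one sign.

Suppose that the links contain a tree on $q=\lceil k^{0.02}\rceil$ hubs. Walk around the tree, using each link twice. Choose disjoint link paths for the steps, and join consecutive ones by passes. This gives a cycle of length $O(q)$. It is even, since each sign occurs twice. Now stretch one pass in each hub in turn. By (\ref{inter}), when we reach a hub only $O(qk^{0.91})<h/2$ of its vertices are in use. Since $qh/5>4k$, we can reach length exactly $2k$, a contradiction.

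For the second assertion, fix a spanning tree of the links of $U$. Choose $\psi$ so that each link $QQ'$ of the tree has sign $\psi(Q)+\psi(Q')$. Following the tree in the same way gives a $(u,v)$-path of length $O(k^{0.02})$ and of the stated parity that avoids $Z$. Stretch one of its passes.
\end{proof}

The next lemma says that clusters interact very little. When the stars are single vertices, its left side is $\sum|U|-|\bigcup U|$, the duplication number of \cite{LS}.

\begin{lemma}\label{stars}
Let $\mathcal F$ be a set of clusters, and let $\mathcal S$ be a family of disjoint stars in $G$. If each $S\in\mathcal S$ meets $d(S)\ge1$ members of $\mathcal F$, then
\[
\sum_{S\in\mathcal S}(d(S)-1)\le k^{0.53}|\mathcal F|.
\]
Moreover, the clusters $U\in\mathcal F$ have disjoint subsets $U^*$ with $|U\setminus U^*|\le k^{0.6}$.
\end{lemma}

\begin{proof}
By Hall's theorem, the second assertion follows from the first, applied to single vertices and to all subfamilies of $\mathcal F$. We prove the first by induction on $q=|\mathcal F|$, the case $q\le1$ being trivial.

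Fewer than $k^{0.44}$ stars meet two given clusters, since otherwise two of their hubs would be linked. So removing one cluster from $\mathcal F$ lowers the sum by at most $k^{0.44}q$. The remaining clusters have sets $U^*$ by induction. It suffices to show that their sum is at most $\frac12k^{0.53}q$. Suppose not.

Whenever $S$ meets $U$, fix a vertex $v(S,U)\in S\cap U$, together with a hub of $U$ and a level at most $J$ containing that vertex. For each $S$, choose a root among the clusters it meets, and join the root to each of the others. This defines a multigraph on the clusters. An edge $UU'$ arising from $S$ carries the path in $S$ from $v(S,U)$ to $v(S,U')$, and has a sign as in the previous proof. Discard parallel edges, keeping at least $\frac12k^{0.09}q$ edges.

Select each cluster with probability $1/2$, and pick one of its hubs at random. Retain an edge if its two ends are selected, its two fixed hubs are picked, and its path misses $U^*$ for every other selected $U$. The path has at most three vertices, so this has probability at least $k^{-0.04}/32$. Hence some outcome retains at least $k^{0.04}q$ edges of one sign. By Lemmas \ref{ball} and \ref{ver} with $R=\lfloor k/(10J)\rfloor$, these edges contain an even cycle of length between $k^{0.03}$ and $2R$.

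If two edges of this cycle come from the same star, they are consecutive and meet at its root. In that case skip the root and use the direct path inside the star. At least half of the clusters on the cycle remain. In each remaining cluster $U$, join the two incident star paths by a pass with inner vertices in $U^*$. The retention rule allows us to do this disjointly. We get a cycle of $G$ of length at most $2R(2J+4)<k$. Its parity is the sum of an even number of equal signs, so it is even. Stretching the passes inside the disjoint sets $U^*$ now gives a $C_{2k}$, a contradiction.
\end{proof}

\subsection{Graphs without near-cliques}

\begin{definition}
A near-clique is a set $K$ of at least $2k-s$ vertices, each of which is non-adjacent to at most $k/100$ other vertices of $K$.
\end{definition}

\begin{lemma}\label{slack}
Suppose that $G$ has no near-clique. If $U$ is a cluster, $Y\subseteq U^+$ and $|Y|\ge h$, then $e(Y)\le(k-1)|Y|-k^{1.7}$.
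\end{lemma}

\begin{proof}
Suppose not, and repeatedly delete vertices of degree at most $k-1$ from $G[Y]$. This cannot exhaust $Y$, since the last $\lfloor h\rfloor$ deletions would each remove at most $h$ edges. We obtain a subgraph $H$ of order $N>k$ and minimum degree at least $k$, with $e(H)>(k-1)N-k^{1.7}$. Put $w=k^{0.25}$, $\xi=w+k^{1.7}/N$ and $\ell_0=\lceil k^{0.03}\rceil$.

\begin{claim}
$H$ has a spanning subgraph $H'$ with at least $(k-\xi)N$ edges in which no cycle, and no pair of disjoint cycles, has total length at least $2k$.
\end{claim}

\begin{proof}
For each hub $Q$ of $U$ choose four \emph{terminals} $z_{Q,1},\dots,z_{Q,4}\in A(Q)$, all distinct. For each pair of terminals, and each length in $[\ell_0,3\ell_0]$ of the parity allowed by Lemma \ref{cluster}, choose a connecting path of that length. By that lemma we can make these \emph{connectors} internally disjoint, with no inner terminals. Their union $Z$ has $O(k^{0.1})$ vertices.

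Independently give each vertex of $G-Z$ color $i$ with probability $k^{-0.8}$ for each $i\in\{1,2,3,4\}$, and otherwise leave it uncolored. For $v\in V(H)$ fix a level $L_{j_v}(Q_v)$ containing it, with $Q_v$ a hub of $U$ and $j_v\le J+1$. Call $v$ \emph{good} if it is uncolored, lies outside $Z$, and for each $i$ has a pass to $z_{Q_v,i}$ whose inner vertices have color $i$.

For a given $v\notin Z$, these passes can be built by choosing each inner vertex from one of at most $k^{J+3}$ sets of size $\lceil b\rceil$ fixed in advance. Each such set contains $J+3$ vertices of every color with probability $1-e^{-\Omega(k^{0.1})}$. So $v$ is good with probability at least $1-5k^{-0.8}$. Let $H'$ consist of the edges with both ends good. For some outcome,
\[
e(H')\ge(1-10k^{-0.8})(e(H)-|Z|N)\ge(k-\xi)N.
\]

Call a $(u,v)$-path \emph{balanced} if its length is congruent to $j_u+\psi(Q_u)+j_v+\psi(Q_v)$ modulo $2$. A cycle $C$ has a balanced subpath of length $\ell$ or $\ell+1$ whenever $1\le\ell\le|C|-2$. Otherwise each edge, being the difference of two unbalanced paths, would be balanced, and then so would every subpath.

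Suppose that $H'$ has two disjoint cycles of total length at least $2k$. Take a balanced subpath of each, of total length $2k-4\ell_0+O(1)$. Extend their four ends to terminals by passes of four different colors. Closing up with any two connectors gives an even cycle, and their lengths can be chosen to make the total exactly $2k$. For a single cycle of length at least $2k$, use one balanced subpath of length $2k-2\ell_0+O(1)$ and one connector.
\end{proof}

Let $C$ be a longest cycle of $H'$. By Theorem \ref{eg} and the claim, $2k-2\xi<|C|<2k$, and $H'-C$ has at most $\xi N$ edges. A vertex $v\notin C$ has no two consecutive $H'$-neighbors on $C$, so the number $d_C(v)$ of such neighbors is less than $k$. If $f$ pairs of vertices of $C$ are non-adjacent in $H'$, counting edges gives
\begin{equation}\label{defect}
f+\sum_{v\in V(H)\setminus C}(k-d_C(v))\le2\xi N.
\end{equation}
If $N\le k^{1.45}$, then $f\le4k^{1.7}$, and deleting $O(k^{0.7})$ vertices from $C$ leaves a near-clique. Hence $N>k^{1.45}$ and $\xi\le2w$.

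By (\ref{defect}) there is a set $T$ of at least $k^{1.4}$ vertices off $C$, each with $d_C\ge k-8w$. Orient $C$, fix $x\in T$, and let $P$ be the set of successors of the $H'$-neighbors of $x$ on $C$. Each $y\in T$ has at most one $H'$-neighbor in $P$, since otherwise $C$ could be lengthened through $x$ and $y$. Thus $|C\setminus P|\le k+8w$, and each $y\in T$ has at least $k-9w$ neighbors in $C\setminus P$.

Let $S$ consist of the vertices of $C\setminus P$ adjacent to at least $2|T|/3$ vertices of $T$. At most $51w$ vertices of $C\setminus P$ are left out, so each $y\in T$ has at least $k-60w$ neighbors in $S$. Any two vertices of $S$ have at least $|T|/3$ common neighbors in $T$. As $G$ is $C_{2k}$-free, $|S|=k-r$ with $1\le r\le60w$.

An \emph{ear} is a path of $G$ of length at least three that meets $S$ exactly in its ends. Its \emph{gain} is its length minus two. It is enough to find disjoint ears, with at most $k^{0.3}$ vertices in all, whose total gain is an even number $2r'\ge2r$. Indeed, common neighbors in $T$ then complete them to a cycle through exactly $k-r'$ vertices of $S$, and this cycle has length $2k$.

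Let $S'$ be the set of vertices outside $S$ with at least $k^{0.3}$ neighbors in $T$. If $|S'|\ge r$, greedily form $r$ disjoint ears of length four, with vertices in $S,T,S',T,S$ in this order.

If $|S'|<r$, then every $y\in T$ has an $H$-neighbor $y^*\notin S\cup S'$. Each vertex serves as $y^*$ for fewer than $k^{0.3}$ vertices $y$. We build $2r+1$ disjoint ears in turn. Choose $y$ with both $y$ and $y^*$ unused. By Lemma \ref{cluster}, there is a path of length at most $\ell_0+1$ from $y^*$ to $S$ that avoids $y$ and all used vertices. Stop it at its first vertex in $S$, and extend it at the other end through $y$ to a new vertex of $S$. These ears use $O(k^{0.28})$ vertices. If their total gain is odd, omit one ear of odd gain. In both cases we obtain a $C_{2k}$, a contradiction.
\end{proof}

The following proposition is all that we need from the discussion so far. Put $\theta=k^{1-\beta/3}$.

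\begin{proposition}\label{dec}
Suppose that $G$ has no near-clique. Then there are disjoint vertex sets $H_1,\dots,H_p$, with $p\ge0$ and union $H$, such that:

(i) each $G[H_i]$ is connected, with radius at most $J+2$;

(ii) any two vertices of $H_i$ are joined in $G$ by a path of length between $k^{0.85}$ and $k^{0.9}$ that avoids any two other prescribed vertices;

(iii) $e(G)\le(k-\frac12)|H|-k^{1.6}p+\theta\,|V(G)\setminus H|$.
\end{proposition}

\begin{proof}
Let there be $q$ clusters, with union $H$. Enlarge the sets $U^*$ of Lemma \ref{stars} so that they partition $H$. For each hub $Q$ of $U$ choose a vertex of $A(Q)\cap U^*$. Passes show that every vertex of $U^*$ is within distance $J+2$ of a chosen vertex in $G[U^*]$. A breadth-first search from the chosen vertices splits $U^*$ into fewer than $k^{0.02}$ sets satisfying (i). These are the sets $H_i$. Thus $p\le k^{0.02}q$, and (ii) holds by Lemma \ref{cluster}.

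For (iii), take a maximal family of disjoint paths of length at most two, each meeting at least two clusters. Let $X_0$ be their vertex set. By Lemma \ref{stars}, $|X_0|\le3k^{0.53}q$. In $G-X_0$, no path of length at most two meets two clusters.

Let $W_2$ be the set of vertices outside $X_0$ that lie in a level at most $2$ of some hub. For $2\le j\le J$, let $W_{j+1}$ be the set of vertices outside $X_0\cup W_2\cup\dots\cup W_j$ with at least $k^{1-\beta/2}$ neighbors in $W_j$. By induction, each vertex of $W_j$ lies in a level at most $j$ of some hub. Indeed, the neighbors in $W_j$ of a vertex of $W_{j+1}$ all belong to one cluster, and $k^{1-\beta/2}\ge(J+1)k^{0.02}b$.

Every edge with an end outside $X_0\cup W_2$ lies in $G_0$. So (\ref{sparse}) gives $|W_{j+1}|\le k^{-\beta/2}|W_j|$, and hence $|W_{J+1}|\le k^{-4}|H|$. Put
\[
W=W_2\cup\dots\cup W_J\subseteq H,\qquad X=X_0\cup W_{J+1},\qquad F=V(G)\setminus(W\cup X).
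\]
The number of edges meeting $F$ is at most
\[
Jk^{1-\beta/2}|F|+k^{1-\beta}(|F|+|X|)\le\theta|F|+k|X|.
\]

Every edge inside $W$ lies inside a cluster. For the edges between $X$ and $W$, take disjoint stars, one centered at each vertex of $X$, with leaves in $W$ and with the leaves of each star in different clusters. Choose them so that the set $X'$ of leaves is maximal. By Lemma \ref{stars}, $|X'|\le|X|+k^{0.53}q$. Call $(x,U)$ \emph{used} if the star at $x$ has a leaf in $U$. There are $|X'|$ used pairs. By maximality, an edge from $x\in X$ to $U\cap W$ either lies inside $X\cup X'$ or belongs to a used pair $(x,U)$.

If $(x,U)$ is used and $x\notin U^+$, then $x$ has fewer than $(J+1)k^{0.02}b<k$ neighbors in $U$. Let $Y_U$ consist of $U\cap W$ and those $x\in U^+$ for which $(x,U)$ is used. We always have $e(Y_U)\le(k-1)|Y_U|$, and Lemma \ref{slack} saves a further $k^{1.7}$ when $|Y_U|\ge h$. A hub has at least $2h$ vertices, all in $W\cup X_0$. So $|Y_U|<h$ forces $|U^*\cap X_0|\ge h/2$, which happens for at most $q/2$ clusters. Altogether,
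\[
e(G)\le(k-1)|W|+\theta|F|-\tfrac12k^{1.7}q+2k^{1.01}(|X|+|X'|).
\]
The last term is $O(k^{1.54}q+k^{-2}|H|)$, and (iii) follows.
\end{proof}

\subsection{Near-cliques}

For a near-clique $K$, let $K^+\supseteq K$ be the set of vertices with at least $0.9k$ neighbors in $K$.

\begin{lemma}\label{near}
Let $K$ be a near-clique.

(i) Let $u,v\in K^+$ be distinct, let $Z\supseteq\{u,v\}$ satisfy $|Z\cap K|\le k/2$, and let $2\le r\le|K\setminus Z|$. Then there is a $(u,v)$-path with exactly $r$ inner vertices, all in $K\setminus Z$.

(ii) If $P$ is the vertex set of a family of disjoint paths with ends in $K^+$, and $|P|\le k/10$, then $|K\cup P|\le2k-1$. In particular, $|K^+|\le2k-1$.
\end{lemma}

\begin{proof}
(i) For $r\le k/10$ choose the inner vertices greedily. For larger $r$, take an $r$-subset of $K\setminus Z$ containing distinct neighbors of $u$ and $v$, and apply Lemma \ref{will}.

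(ii) By adding vertices of $K$ we may assume $|P|\ge2$. Use (i) with $r=2$ to join the paths into one path on at most $0.3k$ vertices. If $|K\cup P|\ge2k$, then (i) closes it to a $C_{2k}$.
\end{proof}

Among the sets $D$ with $K\subseteq D\subseteq K^+$, take a largest one maximizing $e(D)-\frac12\binom{|D|}2$, and call it the \emph{brick} of $K$. Then $2k-s\le|D|\le2k-1$. Every vertex of $D$ has at least $(|D|-1)/2$ neighbors in $D$, and every other vertex has at most $(|D|-1)/2$. In particular, $G[D]$ has diameter at most two.

Choose bricks one after another for as long as possible, each from a near-clique of the graph obtained by deleting the edges inside earlier bricks. Any two chosen bricks share at most one vertex. Indeed, the near-clique $K'$ of a later brick has at most $k/100+1$ vertices in an earlier brick $D$. Two common vertices would therefore be joined by a path with $\lceil s\rceil$ inner vertices in $K'\setminus D$, contradicting Lemma \ref{near}(ii).

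Let $I_0$ be the bipartite incidence graph between the chosen bricks and $V(G)$.

\begin{lemma}\label{ring}
(i) No cycle $C$ of length at most $2k-2$ has an edge in each of two bricks while having at most $k/3$ vertices in each of these two.

(ii) Suppose that a shortest cycle of $I_0$ is $v_1D_1v_2D_2\ldots v_jD_jv_1$, with $j\le2k-2$. Then at least $2k+1-j$ of the pairs $v_iv_{i+1}$ are non-adjacent. In particular, every cycle of $I_0$ contains more than $k$ bricks.
\end{lemma}

\begin{proof}
(i) By Lemma \ref{near}(i), either or both of the two edges can be replaced by paths with between $2$ and $1.5k$ new vertices each. This yields a $C_{2k}$.

(ii) Let $j'$ of the pairs be non-adjacent. Join $v_i$ to $v_{i+1}$ by a shortest path in $G[D_i]$. By minimality of $j$, we get a cycle of length $j+j'$ with at most three vertices in each $D_i$. By (i), $j+j'\ge2k-1$. If equality holds then $j'\ge1$, and replacing a path of length two by one of length three gives a $C_{2k}$. Since $j+j'\ne2k$, we have $j+j'\ge2k+1$.
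\end{proof}

\section{Proofs of Theorems \ref{main1} and \ref{main2}}\label{ub}

After Section \ref{lb}, only the upper bounds remain. Let $G$ be an admissible graph on $n\ge2k$ vertices, with $\tau$ bricks. Let $\bar e$ be the total number of non-adjacent pairs inside bricks. Let $I_0$ have cycle rank $\rho_0$ and $\kappa_0$ components. Counting its edges and using Lemmas \ref{proj} and \ref{ring}, we get
\begin{equation}\label{euler}
\sum_D(|D|-1)=n-\kappa_0+\rho_0,\qquad \rho_0\le\mu_k(\tau),
\end{equation}
where we set $\mu_g(0)=0$. Since $\tau\le n^2$, Lemma \ref{mu}(i) gives $\rho_0\le k^{6c}\tau$. Therefore
\begin{equation}\label{tau}
\tau\le(1+O(k^{-0.2}))\frac n{2k}.
\end{equation}

\subsection{The basic inequality}

Fix a brick $D$ and put $x_D=2k-1-|D|\le s$. Let $Y'_D$ be the set of vertices outside $D$ with at least $k/2$ neighbors in $D$. Take a maximal family of disjoint paths $uyu'$ with $u,u'\in D$ and $y\notin D\cup Y'_D$. Let $Y''_D$ be the set of their middle vertices and $Z_D$ the set of their ends. Put $Y_D=Y'_D\cup Y''_D$.

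We have $|Y_D|\le x_D$. Otherwise $x_D+1$ vertices of $Y_D$ are the middle vertices of disjoint paths of length two with ends in $D$. Adding the remaining vertices of $D$ outside its near-clique as trivial paths contradicts Lemma \ref{near}(ii). Hence the number of edges inside $D$ or between $D$ and $Y_D$ is at most
\begin{equation}\label{trim}
e(D)+x_D\frac{|D|-1}2-\frac k3|Y''_D|
=(k-\tfrac12)(|D|-1)-\Big(\binom{|D|}2-e(D)\Big)-\frac k6|Z_D|.
\end{equation}

Delete these edges for every $D$, discard isolated vertices, and call the result $G'$. It has no near-clique, so Proposition \ref{dec} applied to $G'$ gives sets $H_1,\dots,H_p$ with union $H$. Let $X=V(G')\setminus(H\cup\bigcup_DZ_D)$, and let $M$ be a minimal set of edges of $G'$ covering $X$. Since $|X|\le2|M|$ and $\theta\le k/6$, (\ref{trim}) yields
\begin{equation}\label{first}
e(G)\le(k-\tfrac12)\Big(\sum_D(|D|-1)+|H|\Big)-\bar e-k^{1.6}p+2\theta|M|.
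\end{equation}

Each edge of $M$ has an end in $X$ that lies on no other edge of $M$. Fix one such end and call it a \emph{leaf}; call the other end its \emph{parent}. The edges of $M$ and of the graphs $G'[H_i]$ divide $V(G)$ into components, which we call \emph{groups}. A group is a star or a set $H_i$ with some leaves attached. It has diameter at most $2J+6$.

\begin{claim}
No brick contains two vertices of the same group.
\end{claim}

\begin{proof}
Suppose that $u,v\in D$ lie in one group. Let $\hat u$ be the parent of $u$ if $u$ is a leaf, and $\hat u=u$ otherwise. Define $\hat v$ likewise. Recall that $G'$ has no edge inside $D$ or between $D$ and $Y_D$.

If $\hat u=\hat v$, then $u$ and $v$ are both leaves, so $u,v\notin Z_D$ and $\hat u\notin D\cup Y_D$. The path $u\hat uv$ contradicts the maximality in the definition of $Y''_D$. Otherwise $\hat u$ and $\hat v$ lie in one $H_i$. Proposition \ref{dec}(ii) gives a $(u,v)$-path in $G'$ of length between $k^{0.85}$ and $k^{0.9}+2$. No two consecutive vertices of it lie in $D$, so more than $s$ of its vertices lie outside $D$. This contradicts Lemma \ref{near}(ii).
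\end{proof}

Form $I_1$ from $I_0$ by identifying each $H_i$ to one vertex, and form $I_2$ by identifying each group to one vertex. By the claim both graphs are simple. Let $I_i$ have cycle rank $\rho_i$ and $\kappa_i$ components. All three incidence graphs have the same number of edges, so
\[
\sum_D(|D|-1)+|H|=n+p-\kappa_1+\rho_1,\qquad
|M|=\kappa_1-\kappa_2+\rho_2-\rho_1\le\kappa_1-1+\rho_2.
\]
Substituting in (\ref{first}), we obtain the basic inequality
\begin{equation}\label{basic}
e(G)\le(k-\tfrac12)(n-1+\rho_1)-(k-3\theta)(\kappa_1-1)+2\theta\rho_2-\bar e-\tfrac12k^{1.6}p.
\end{equation}
It remains to estimate $\rho_1$ and $\rho_2$. Put $g=\lfloor k/(10J)\rfloor$.

\begin{claim}\label{r2}
Every cycle of $I_1$ or $I_2$ contains more than $g$ bricks. Hence $\rho_2\le\mu_g(\tau)$.
\end{claim}

\begin{proof}
Suppose that a cycle contains $j$ bricks, where $2\le j\le g$. Cross each identified set on it by a path of length at most $2J+6$ inside that set. Then cross each brick by a path with two new inner vertices, using Lemma \ref{near}(i). This gives a cycle of $G$ of length at most $j(2J+9)\le k/3$, contrary to Lemma \ref{ring}(i). The bound on $\rho_2$ follows from Lemma \ref{proj}.
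\end{proof}

\begin{claim}\label{r1}
$\displaystyle\rho_1\le\rho_0+O\Big(\frac{\tau\log n}{k\log k}\Big)+k^{1/4}p$.
\end{claim}

\begin{proof}
Let $\ell=\lfloor g\log k/(20\log n)\rfloor$, so that $1\le\ell\le g/20$. Delete $\rho_0$ edges to turn $I_0$ into a forest, and root each tree at a vertex of $G$. The depth of a brick is the number of bricks on its path to the root. Some residue class of depths modulo $\ell$ contains at most $\tau/\ell$ bricks. Delete the edges from these bricks towards their roots. In the resulting forest $T$, every path contains at most $2\ell$ bricks.

Deleting the same edges from $I_1$ leaves cycle rank at least $\rho_1-\rho_0-\tau/\ell$. The remaining graph has the same cycle rank as the following bipartite multigraph: its classes are the components of $T$ and the sets $H_i$, and each $v\in H$ joins the component and the set containing $v$. Indeed, both arise by contracting a forest in the graph obtained from $T$ by adding, for each $i$, a vertex adjacent to all of $H_i$.

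A cycle of this multigraph through $j$ of the sets $H_i$ gives a closed trail of $I_1$ through at most $2\ell j$ bricks. So $j>g/(2\ell)$ by Claim \ref{r2}. By Lemmas \ref{proj} and \ref{mu}(i), the rank of the multigraph is at most $pn^{5\ell/g}\le k^{1/4}p$.
\end{proof}

\subsection{The upper bound for Theorem \ref{main1}}

Suppose that $n<2(k-1)(k+2)$ and $e(G)>(k-\frac12)(n-1)$. This forces $n\ge2k$, and $\tau\le1.01k$ by (\ref{tau}). A graph of girth greater than $k$ and cycle rank at least two has at least $3k/2$ vertices, so $\rho_0\le1$. Claim \ref{r2} and Lemma \ref{mu}(i) give $\rho_2=O(\log k)$, and Claim \ref{r1} gives $\rho_1\le O(1)+k^{1/4}p$. Now (\ref{basic}) forces $p=0$. Thus $I_1=I_0$ and
\[
(k-3\theta)(\kappa_0-1)+\bar e<k\rho_0+o(k).
\]
If $\rho_0=0$, this gives $\bar e=o(k)$. If $\rho_0=1$, Lemma \ref{ring}(ii) gives $\bar e\ge2k+1-\tau\ge0.99k$. In both cases $\kappa_0=1$.

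Suppose that an edge $uv$ lies in no brick. A shortest $(u,v)$-path in $I_0$ contains $j\ge2$ bricks. Cross each of them by a shortest path inside it, and add the edge $uv$. This gives a cycle of $G$ with at most three vertices in each of these bricks. If $\rho_0=0$, its length is at most $\tau+\bar e+1\le1.1k$. If $\rho_0=1$, the path misses at least $k/2-1$ bricks of the unique cycle of $I_0$, so the length is at most $2j+1\le1.1k$. Either case contradicts Lemma \ref{ring}(i).

Hence all edges lie in bricks, and (\ref{euler}) gives
\[
e(G)=(k-\tfrac12)(n-1+\rho_0)-\bar e-\tfrac12\sum_Dx_D(|D|-1).
\]
It follows that $\rho_0=1$, that every $x_D$ is zero, and that $2k+1-\tau\le\bar e\le k-1$. So $\tau\ge k+2$ and $n=(2k-2)\tau\ge2(k-1)(k+2)$, a contradiction. \hfill$\Box$

\subsection{The upper bound for Theorem \ref{main2}}

Let $t=\lfloor n/2k\rfloor\ge k^2$ and $\mu=\mu_k(t)$. By (\ref{tau}), $\tau\le(1+k^{-0.1})t$. If $\tau>t$, apply Lemma \ref{reg} with $\tau$ in place of $t$. In any case,
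\[
\rho_0\le\mu_k(\tau)\le(1+O(k^{-0.1}))\mu.
\]
Lemma \ref{mu}(ii) gives $\tau\log n=O(k\mu)$. Hence Claim \ref{r1} gives $\rho_1\le(1+O(1/\log k))\mu+k^{1/4}p$. By Claim \ref{r2}, Lemma \ref{mu}(i), and the inequality $e^x-1\le xe^x$,
\[
\rho_2\le\tau(n^{3/g}-1)\le\frac{3\tau\log n}{g}\,n^{3/g}\le k^{\beta/6}\mu,
\]
since $c$ is small. Thus $\theta\rho_2=O(k\mu/\log k)$, and (\ref{basic}) becomes
\[
e(G)\le(k-\tfrac12)n+(1+O(1/\log k))k\mu.
\]
This proves the theorem. \hfill$\Box$

\subsection{The corollaries}

\noindent{\bf Proof of Corollary \ref{cor1}.} For $n\le k^{ck}$, combine Theorem \ref{main2} with Lemma \ref{mu}. Constant factors in front of $n^{\Theta(1/k)}-1$ can be moved into the exponent by convexity.

For $n>k^{ck}$, the upper bound follows from Theorem \ref{pik}. If also $n\le k^{20k}$, disjoint copies of an extremal graph on $\lfloor k^{ck/2}\rfloor$ vertices have $(k+k^{\Omega(1)})n$ edges, which is enough. If $n>k^{20k}$, take disjoint copies of an Erd\H{o}s--Sachs graph of degree $\lfloor n^{1/(4k)}\rfloor\ge k^5$ and girth greater than $2k$. \hfill$\Box$

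\medskip\noindent{\bf Proof of Corollary \ref{cor2}.} Suppose that the first $r$ colors contain no $C_m$. By Theorem \ref{main2}, their union has average degree at most $(r+o(1))m$ on any set of between $n$ and $2n$ vertices. Choose a vertex of least degree in this union, delete its closed neighborhood, and do this $q$ times. At most $(qr+o(1))m$ vertices are deleted. The chosen vertices and any $n$ remaining ones form a book in the last color.

For the lower bound, take distinct primes $p_1,p_2<m$, both asymptotic to $m$. Any set of at least $n\ge m^4$ vertices can be partitioned into affine planes of orders $p_1$ and $p_2$. In each plane, color the pairs on the lines of $r$ parallel classes with the first $r$ colors, one color per class. Give all other pairs the last color. The first $r$ colors contain no $C_m$. In their union, all degrees are $(r+o(1))m$, and non-adjacent vertices have at most $r^2$ common neighbors. So there is no $B_n^{(q)}$ in the last color on $n+(qr-o(1))m$ vertices. \hfill$\Box$

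\section{Concluding remarks}

\noindent
$\bullet$ Theorem \ref{main2} can be read in both directions. Letting the cycle length grow makes the leading term accessible. On the other hand, an explicit second term would determine $\mu_k(t)$ asymptotically for $k^2\le t\le k^{ck/2}$, which is an open form of the girth problem.

\medskip\noindent
$\bullet$ The proof gives a very small $c$ and requires a very large $k$. We do not know for which small $k$ Theorem \ref{main1} holds. It is also natural to ask whether the excess over the Erd\H{o}s--Gallai bound is asymptotic to $k\mu_k(\lfloor n/2k\rfloor)$ for all $n\ge2k^3$ at which this quantity is $o(kn)$.

\end{document}
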